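# Airy functions and the hypertranscendence of higher theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\sum_{n\ge1}z^{n^k}$ satisfies no algebraic differential equation when $k\ge3$. This was conjectured by P. Chowla and S. Chowla in 1984 and, for $k=3$, again by Pak. More generally, we determine all polynomials $P$ for which $\sum z^{P(n)}$ satisfies such an equation. We also prove that the series $\sum n^j\omega^n z^{n^k}$, with $k\ge3$, $j\ge0$ and $|\omega|=1$, are algebraically independent. The proof extends to infinite sums the Galois-theoretic argument of Di Vizio, Hardouin and Wibmer for the independence of transforms of the Airy function.

## 1. Introduction

A series or function is *differentially algebraic* if it satisfies a nonzero polynomial equation $Q(z,f,f',\dots,f^{(r)})=0$, and *hypertranscendental* otherwise. The differentially algebraic elements of $\mathbb C((z))$ form a differential field $\mathcal D$. A family is *differentially independent* if its members and all their derivatives are algebraically independent.

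### The problem and previous results

Put $\theta_k(z)=\sum_{n\ge1}z^{n^k}$. Jacobi [J] proved that $\theta_2\in\mathcal D$. Chowla and Chowla [CC] conjectured that $\theta_k\notin\mathcal D$ for every $k\ge3$. Pak's ICM survey [P, §2.1] restates the case $k=3$, among problems "unapproachable with existing tools".

Fabry's gap theorem excludes *linear* differential equations for $\theta_k$. For nonlinear equations, Ostrowski [O] treated series $\sum a_iz^{n_i}$ with $n_{i+1}/n_i\to\infty$. The gap theorem of Lipshitz and Rubel [LR] includes Hadamard gaps $n_{i+1}/n_i\ge\rho>1$, but does not reach exponents of polynomial growth. The Galois-theoretic criteria of [HS, ADH] require a linear difference equation for the series. To my knowledge, the conjecture was open for every $k\ge3$.

### Results

**Theorem 1.** *Let $P\in\mathbb Q[x]$ be a nonconstant integer-valued polynomial with positive leading coefficient. Then $\sum_{n\ge1}z^{P(n)}$ is differentially algebraic if and only if either $\deg P=1$, or $P=a_2x^2+a_1x+a_0$ with $a_1/a_2\in\mathbb Z$.*

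Thus only the geometric series and Jacobi's theta constants give differentially algebraic examples.

**Theorem 2.** *The series*
$$\Theta_{k,d,\omega,j}(z)=\sum_{n\ge1}n^j\omega^nz^{dn^k}$$
*are algebraically independent over $\mathcal D$. Here $k\ge3$, $j\ge0$, $|\omega|=1$, and $d$ runs over the $k$-th-power-free positive integers. In particular, the series $\theta_k(z^m)$, for $k\ge3$ and $m\ge1$, are differentially independent over $\mathcal D$.*

Each theorem contains the conjecture. Theorem 2 also shows that the modular equations of $\theta_2$ have no analogue in higher degree.

Apart from the quadratic case, both theorems follow from a result on sums of Fourier integrals. Call $c:\mathbb R\to\mathbb C$ a *weight* if it is bounded and supported in an arithmetic progression $\xi_0+\ell\mathbb Z$. For $k\ge2$, $j\ge1$ and $\operatorname{Re}t>0$, put
$$F_{k,c,j}(t)=\sum_\xi c(\xi)\int_0^\infty x^je^{-tx^k+i\xi x}\,dx .$$
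Two integrations by parts show that the integral is $O(\xi^{-2})$, so the sum converges.

**Theorem 3.** *Let $(k_s,c_s)$ be a finite family of integers $k_s\ge3$ and weights $c_s$. Suppose that, for each $s$, there are infinitely many $\xi>0$ such that*
$$c_s(\xi)\ne0,\qquad c_{s'}(\xi)=0\ \text{ for all } s'\ne s \text{ with } k_{s'}=k_s. \tag{1}$$
*Then the functions $F_{k_s,c_s,j}$, for all $s$ and all $j\ge1$, are algebraically independent over $\mathbb C$.*

### Method

The main idea comes from Di Vizio, Hardouin and Wibmer [DHW, §6 and Appendix A.4]. Suppose that a linear differential equation has an almost simple Galois group. Then the solution fields of its transforms are algebraically independent, unless two of the Galois groups are linked, modulo their centres, by the graph of an isomorphism. They deduce that $\operatorname{Ai}(x),\operatorname{Ai}(x+1),\dots$ are algebraically independent. The group theory goes back to Goursat, Kolchin and Ribet, and to Chatzidakis, Hrushovski and Peterzil.

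Poisson summation turns $\theta_2$ into a sum of dilates of a Gaussian, and these are algebraically dependent. For $k\ge3$ it produces dilates of a generalized Airy function, which we show to be independent by the argument above (§4).

We pass to the infinite sum by linearizing a hypothetical relation (§5), as Ostrowski [O] did for Dirichlet series. Galois theory replaces his hypothesis that the exponents have infinite rank over $\mathbb Q$. This is why Theorem 3 allows arbitrary infinite supports.

## 2. Convergent and formal expansions

Fix a finite set $\mathcal K$ of integers $k\ge2$ and a countable set $\Xi\subset\mathbb R$. Write $\kappa=k/(k-1)$. Let $M$ be a common multiple of the numbers $2k(k-1)$ for $k\in\mathcal K$. Put $t=u^M$ and $K=\mathbb C(u)$.

**Exponents.** Let $\Gamma$ be the countable additive group generated by the functions
$$\lambda\,(k-1)(|\xi|/k)^{\kappa}\,t^{-1/(k-1)}\qquad(k\in\mathcal K,\ \xi\in\Xi,\ \lambda\text{ a root of unity}).$$
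We work on a segment $\mathcal R=\{\arg t=\phi,\ 0<|t|\le1\}$, with principal values of powers of $t$. For $\gamma=\sum_k\gamma_kt^{-1/(k-1)}\in\Gamma$, put $\rho_k(\gamma)=\operatorname{Re}(\gamma_ke^{-i\phi/(k-1)})$. On $\mathcal R$ we have
$$\operatorname{Re}\gamma=\sum_k\rho_k(\gamma)X_k,\qquad X_k=|t|^{-1/(k-1)}.$$

Choose $\phi\in(0,\pi/2)\setminus\pi\mathbb Q$ such that $\rho=(\rho_k):\Gamma\to\mathbb R^{\mathcal K}$ is injective. Only countably many $\phi$ are excluded. Order $\Gamma$ lexicographically through $\rho$, with the smallest $k$ first. We write $\|\cdot\|$ for the $\ell^1$ norm on $\mathbb R^{\mathcal K}$.

Let $\mathbb T$ be the Hahn field of formal sums $\sum f_\gamma e^{-\gamma}$ with $f_\gamma\in\mathbb C((u))$ and well-ordered support in $\Gamma$. We call $f_\gamma e^{-\gamma}$ the *term of exponent $\gamma$*. The derivation $d/du$ acts termwise. Its field of constants is $\mathbb C$: for $\gamma\ne0$, the function $d\gamma/du$ has a pole of order at least $2$, so it is not the logarithmic derivative of a Laurent series.

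**Borel sums.** A function $f(\tau)$ is a *Borel sum* in the direction $\psi$ if it is holomorphic on a sector $|\arg\tau-\psi|<\pi/2+\eta$, with $\eta>0$, and satisfies there
$$\Big|f(\tau)-\sum_{l<N}f_l\tau^l\Big|\le C^{N+1}N!\,|\tau|^N\qquad(|\tau|\le1,\ N\ge0)$$
for some constants $f_l$ and $C$. It suffices to check this when $N$ is a multiple of a fixed integer.

Let $\mathcal A$ be the $\mathbb C[u,u^{-1}]$-algebra of functions on $\mathcal R$ generated by the Borel sums, in the direction of $\mathcal R$, in the variables $t^{1/(k-1)}$ for $k\in\mathcal K$. We use the following standard fact.

**(QA)** *The asymptotic expansion $f\mapsto\hat f$ is an injective homomorphism $\mathcal A\to\mathbb C((u))$.*

For a single $k$, which suffices for Theorem 1, this is Watson's uniqueness theorem. In general, the generators are sums of levels $M/(k-1)$ in the variable $u$, all in the same direction. The series that are multisummable for these levels in this direction form an algebra. On this algebra, summation is a homomorphism that extends summation at each single level [MR; B, Ch. 6]. This gives (QA).

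Call a series $\sum_{\gamma\in S}f_\gamma e^{-\gamma}$, with $f_\gamma\in\mathcal A$, *admissible* if:

- $\rho(S)$ lies in a product of closed discrete subsets of $[0,\infty)$;
- $|f_\gamma|\le C_\gamma|t|^{-B}$ on $\mathcal R$, where $B$ is independent of $\gamma$ and $\sum C_\gamma e^{-\|\rho(\gamma)\|}<\infty$.

Admissible series form an algebra and converge absolutely on $\mathcal R$. Each has a *formal image* $\sum\hat f_\gamma e^{-\gamma}\in\mathbb T$.

**Lemma 4.** *The sums of admissible series satisfy the same polynomial relations over $K$ as their formal images.*

*Proof.* The sum and the formal image are algebra homomorphisms, and the second is injective by (QA). It remains to show that the first is injective.

Suppose that a nonzero admissible series has sum zero, and let $\gamma_0$ be its least exponent. For any other exponent $\gamma$, put $\Delta=\rho(\gamma-\gamma_0)$. By discreteness, the first nonzero coordinate of $\Delta$ is at least some $\eta>0$ independent of $\gamma$. Every coordinate is at least $-\|\rho(\gamma_0)\|$.

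Put $X=\min_kX_k$. Since $X_{k'}/X_k\to0$ for $k'>k$, we have for small $t$, uniformly in $\gamma$,
$$\operatorname{Re}(\gamma-\gamma_0)\ge\tfrac12\|\Delta\|X\ge\tfrac14\eta X+\|\Delta\|.$$
Hence $f_{\gamma_0}=O(|t|^{-B}e^{-\eta X/4})$. Thus $\hat f_{\gamma_0}=0$, and (QA) gives $f_{\gamma_0}=0$, a contradiction. ∎

## 3. The expansion of $F_{k,c,j}$

Fix $k\in\mathcal K$, and put $\epsilon=e^{2\pi i/k}$ and
$$g(w)=\int_0^\infty e^{-x^k+wx}dx,\qquad g_\nu(w)=\epsilon^\nu g(\epsilon^\nu w),\qquad A_\nu=g_\nu-g_{\nu+1}.$$
Then $g_\nu$ is the same integral taken along $\epsilon^\nu\mathbb R_+$, and $A_\nu(w)=\epsilon^\nu A_0(\epsilon^\nu w)$. Integration by parts gives $kg_\nu^{(k-1)}-wg_\nu=1$. So each $A_\nu$ solves the generalized Airy equation
$$k\,y^{(k-1)}=w\,y. \tag{2}$$
In §§3–5, superscripts $(j)$ denote derivatives with respect to $w$. With $w_\xi=i\xi t^{-1/k}$, we have
$$F_{k,c,j}=t^{-(j+1)/k}\sum_\xi c(\xi)\,g^{(j)}(w_\xi).$$

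**Lemma 5.** *Let $0<\eta<\pi/2$ and $|\arg w-\pi|<\frac\pi2+\frac\pi{2k}-\eta$. For all $j,N\ge0$,*
$$\Big|g^{(j)}(w)-\sum_{l<N}\frac{(-1)^l(j+kl)!}{l!\,(-w)^{j+kl+1}}\Big|\le\frac{(j+kN)!}{N!\,(|w|\sin\eta)^{j+kN+1}}.$$

*Proof.* Rotate the path to a ray on which $|\arg x|<\pi/(2k)$ and $|\arg(-wx)|\le\pi/2-\eta$. On this ray $\operatorname{Re}x^k\ge0$, so
$$\Big|e^{-x^k}-\sum_{l<N}(-x^k)^l/l!\Big|\le|x|^{kN}/N!.$$
Multiply by $x^je^{wx}$ and integrate. ∎

**Lemma 6.** *Put $W=(w/k)^\kappa$. For $\pi/2<\kappa\arg w<3\pi/2$ and $j\ge0$,*
$$A_0^{(j)}(w)=W^{(j+1)/k-1/2}\,e^{(k-1)W}\,h_j(1/W).$$
*In each of these directions, $h_j$ is a Borel sum with nonzero constant term.*

*Proof.* First take $\kappa\arg w=\pi$, so that $W<0$. Substitute $x=W^{1/k}y$ and put $\zeta(y)=ky-y^k-(k-1)$. This gives
$$A_0^{(j)}(w)=W^{(j+1)/k}e^{(k-1)W}\int y^je^{W\zeta(y)}dy,$$
along a path from $e^{i\pi/k}\infty$ to $e^{-i\pi/k}\infty$. Use the path of steepest descent
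$$y=re^{i\vartheta},\qquad r^{k-1}=\frac{k\sin\vartheta}{\sin k\vartheta},\qquad|\vartheta|<\pi/k.$$
On this path $\zeta$ is real, and its only critical point is the nondegenerate point $y=1$. So $\zeta$ increases from $0$ to $\infty$ on each half of the path.

Let $y_+$ and $y_-$ be the inverse functions on the upper and lower halves. The integral becomes
$$\int_0^\infty e^{W\zeta}b_j(\zeta)\,d\zeta,\qquad b_j=y_-^j\frac{dy_-}{d\zeta}-y_+^j\frac{dy_+}{d\zeta}.$$
Near $0$, the function $\zeta^{1/2}b_j$ is holomorphic and nonzero. The critical values of $\zeta(y)$ are $(k-1)(\lambda-1)$ with $\lambda^{k-1}=1$, and none has positive real part. So the algebraic function $b_j$ is holomorphic on $\operatorname{Re}\zeta>0$, with polynomial growth at infinity.

Rotate the ray of integration within this half-plane and expand $b_j$ at $0$. The usual estimate for Laplace integrals shows that $h_j=W^{1/2}\int e^{W\zeta}b_j\,d\zeta$ extends to $|\arg W-\pi|<\pi$ and satisfies the Borel-sum bounds on closed subsectors. Its constant term is nonzero. The stated identity follows by analytic continuation. ∎

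Asymptotic expansions on open sectors can be differentiated. Thus Lemma 6 with $j=0$ gives a nonzero formal solution of (2), whose derivatives are the expansions for $j\ge1$. Continuing it formally around $w=\infty$ gives a fundamental system with exponential factors $e^{\lambda(k-1)W}$, where $\lambda^{k-1}=1$.

For $\xi\in\Xi\setminus\{0\}$, substitute $w=w_\xi$ in this fundamental system. We obtain a $(k-1)$-dimensional space of solutions
$$V_{k,\xi}\subset\mathbb T.$$

We now decompose $g$. In what follows, $\pm$ is the sign of $\xi$. On $\mathcal R$ we have $\arg w_\xi=\pm\psi_\pm$, where $\psi_\pm=\pi/2\mp\phi/k$. Since $\phi\notin\pi\mathbb Q$, there are unique integers $\nu_\pm$ with
$$|\psi_\pm+2\pi\nu_\pm/k-\pi|<\pi/k. \tag{3}$$
They satisfy $\nu_+\ge1$ and $\nu_-\ge0$. As $\pi/\kappa=\pi-\pi/k$, we also have
$$\pi/2<\kappa(\psi_\pm+2\pi\mu/k)<\pi\qquad(0\le\mu<\nu_\pm). \tag{4}$$

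For an entire function $f$, write $f^+=f$ and $f^-(w)=\overline{f(\bar w)}$. Since $g^-=g$, we have $g=g^\pm_{\nu_\pm}+\sum_{0\le\mu<\nu_\pm}A^\pm_\mu$. For a weight $c$ supported in $\Xi$ and $j\ge1$, this gives
$$F_{k,c,j}=H_{k,c,j}+\sum_{\xi\ne0}\ \sum_{0\le\mu<\nu_\pm}c(\xi)\,t^{-(j+1)/k}(A_\mu^\pm)^{(j)}(w_\xi), \tag{5}$$
where
$$H_{k,c,j}=c(0)g^{(j)}(0)\,t^{-(j+1)/k}+\sum_{\xi\ne0}c(\xi)\,t^{-(j+1)/k}(g^\pm_{\nu_\pm})^{(j)}(w_\xi).$$

**Proposition 7.** *We have $H_{k,c,j}\in\mathcal A$, and (5) is an admissible series. The summand indexed by $(\xi,\mu)$ has a single exponent $\gamma(k,\xi,\mu)\in\mathbb C\,t^{-1/(k-1)}$, and*
$$\rho_k(\gamma(k,\xi,\mu))=(k-1)(|\xi|/k)^\kappa\,\big|\cos\big(\kappa(\psi_\pm+2\pi\mu/k)\big)\big|>0. \tag{6}$$
*For $\xi>0$, the summand $(\xi,0)$ has strictly smaller exponent than every other summand $(\xi',\mu)$ with $|\xi'|\ge\xi$.*

*Proof.* By (3), Lemma 5 applies to all the functions $(g^\pm_{\nu_\pm})^{(j)}(w_\xi)$ on one sector $|\arg t-\phi|<(k-1)\pi/2+\eta$, for small $\eta$. Sum its estimates over $\xi\neq0$. The sum in $H_{k,c,j}$ then has an expansion in powers of $t$, with $N$-th remainder at most
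$$C^{N+1}\frac{(j+kN)!}{N!}|t|^N\sum_{\xi\ne0}|c(\xi)|\,|\xi|^{-j-kN-1}\le C_1^{N+1}\big((k-1)N\big)!\,|t|^N.$$
So this sum is a Borel sum in $t^{1/(k-1)}$, and $H_{k,c,j}\in\mathcal A$.

By (4), Lemma 6 applies to each remaining summand. It writes the summand as $fe^{-\gamma}$, where $\gamma$ satisfies (6), $f\in\mathcal A$, and $|f|\le C(1+|\xi|)^B|t|^{-B}$ uniformly in $\xi$. This proves admissibility.

The last assertion follows from (6), because $\psi_+<\psi_-$ and $|\cos|$ is strictly increasing on $(\pi/2,\pi)$. ∎

The formal image of $A_\mu^\pm(w_\xi)$ is a nonzero element of $V_{k,\xi}$.

## 4. Independence of the dilated Airy functions

In this section and the next, all elements of $\mathcal K$ are at least $3$. Let $L_{k,\xi}\subset\mathbb T$ be the differential field generated over $K$ by $V_{k,\xi}$. It is a Picard–Vessiot extension of $K$, because $\mathbb T$ has constants $\mathbb C$.

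By a theorem of Katz [K, Theorem 4.2.7] (see also [HJ, Proposition 4.1.1]), the Galois group of $y^{(n)}=wy$ over $\mathbb C(w)$ is $\mathrm{SL}_n$ for odd $n\ge3$ and $\mathrm{Sp}_n$ for even $n\ge2$. Equation (2) is a rescaling of this equation with $n=k-1$. A finite extension of the base field does not change a connected Galois group.

Hence $\operatorname{Gal}(L_{k,\xi}/K)$ is $\mathrm{SL}_{k-1}$ for even $k$ and $\mathrm{Sp}_{k-1}$ for odd $k$. In both cases it is connected, has a simple Lie algebra, and acts transitively on $V_{k,\xi}\setminus\{0\}$.

**Proposition 8.** *Let $\xi\in\Xi$ be positive and let $0\ne y\in V_{k,\xi}$. Then $y,y^{(1)},\dots,y^{(k-2)}$ are algebraically independent over the compositum of $K$ and all the $L_{k',\xi'}$ with $(k',|\xi'|)\ne(k,\xi)$.*

*Proof.* It suffices to consider finitely many such fields $L_1,\dots,L_r$. Put $L_0=L_{k,\xi}$, $E=KL_1\cdots L_r$ and $L=L_0E$.

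The Lie algebra $\mathfrak m$ of $\operatorname{Gal}(L/K)$ consists of the $K$-linear derivations of $L$ that commute with $d/du$ [PS, Proposition 1.27]. Restriction gives surjections $\pi_m:\mathfrak m\to\mathfrak g_m$ onto the simple Lie algebras of the groups $\operatorname{Gal}(L_m/K)$. For $m\ge1$, the ideal $\pi_0(\ker\pi_m)$ is either $0$ or $\mathfrak g_0$.

Suppose that it is $0$. Then $\pi_0=\varphi\circ\pi_m$ for an isomorphism $\varphi:\mathfrak g_m\to\mathfrak g_0$. Consider the derivation of $\mathbb T$ given by
$$D\Big(\sum f_\gamma e^{-\gamma}\Big)=\sum\gamma_kf_\gamma e^{-\gamma},$$
where $\gamma_k$ is the coefficient of $t^{-1/(k-1)}$ in $\gamma$. It kills $K$ and commutes with $d/du$. So it preserves each solution space and defines an element of $\mathfrak m$. The operators $\operatorname{ad}\pi_0(D)$ and $\operatorname{ad}\pi_m(D)$ must then have the same spectral radius.

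If $k'\ne k$, then $D$ vanishes on $V_{k',\xi'}$. On $V_{k,\xi'}$, its eigenvalues are the vertices of a regular $(k-1)$-gon centred at $0$, of radius $(k-1)(|\xi'|/k)^\kappa$. For $k=3$ this means two opposite points.

In the latter case, the spectral radius in the adjoint representation is the diameter of the polygon. This is clear for $\mathfrak{sl}$, and for $\mathfrak{sp}$ it follows from $\mathfrak{sp}(V)\cong\operatorname{Sym}^2V$. The diameter equals $C_k|\xi'|^\kappa$ with $C_k>0$. Equality of the spectral radii therefore forces $(k',|\xi'|)=(k,\xi)$, a contradiction.

Thus $\pi_0(\ker\pi_m)=\mathfrak g_0$ for every $m\ge1$. The iterated bracket of these kernels lies in their intersection, and $[\mathfrak g_0,\mathfrak g_0]=\mathfrak g_0$. So the intersection also maps onto $\mathfrak g_0$. Therefore $\operatorname{Gal}(L/E)$ maps onto $\operatorname{Gal}(L_0/K)$.

By transitivity, a polynomial over $E$ that vanishes at $(y,\dots,y^{(k-2)})$ vanishes at the corresponding vector of every nonzero solution. The Wronskian matrix is invertible, so these vectors are Zariski dense in $L^{k-1}$. The polynomial is therefore zero. ∎

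## 5. Proof of Theorem 3

Let $\mathcal K$ be the set of the $k_s$, and let $\Xi$ be the union of the supports of the $c_s$. For $\alpha=(s,j)$, let $\tilde F_\alpha\in\mathbb T$ be the formal image of the series (5) for $F_{k_s,c_s,j}$.

Suppose the theorem is false. By Lemma 4, $Q(\tilde F)=0$ for some nonzero polynomial $Q$ over $\mathbb C$. Choose $Q$ of least total degree. From now on, consider only the variables that occur in $Q$.

Let $k$ be the least $k_s$ among these variables, and let $J$ be the set of those with $k_s=k$. By minimality, $\partial_\alpha Q(\tilde F)\ne0$ for $\alpha\in J$. Let $\gamma_0$ be the least exponent occurring in these series. Let $v_\alpha$ be the term of exponent $\gamma_0$ in $\partial_\alpha Q(\tilde F)$. Fix $s$ such that some $v_{(s,j)}$ is nonzero, and set $v_{(s,j)}=0$ when $(s,j)\notin J$.

**Step 1: each new Airy function is independent of the earlier terms.** For real $\xi>0$, let $N_\xi$ be the compositum of $K$, all the $L_{k',\xi'}$ with $k'>k$, and all the $L_{k,\xi'}$ with $0<|\xi'|<\xi$. Let $\hat H$ be the finite tuple of the series $\hat H_{k_{s'},c_{s'},j}$ attached to the variables of $Q$. Put $E_\xi=N_\xi(\hat H)$.

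For positive $\xi\in\Xi$, let $y_\xi\in V_{k,\xi}$ be the formal image of $A_0(w_\xi)$, and put $\mathbf y_\xi=(y_\xi,\dots,y_\xi^{(k-2)})$.

The transcendence degree of $\hat H$ over $N_\xi$ is nonincreasing in $\xi$, so it is eventually constant. Since $N_\xi\subset N_\xi(\mathbf y_\xi)\subset N_{\xi+1}$, adjoining $\mathbf y_\xi$ to $N_\xi$ does not change this degree when $\xi$ is large. Additivity of transcendence degree and Proposition 8 give
$$\operatorname{trdeg}\big(E_\xi(\mathbf y_\xi)/E_\xi\big)=\operatorname{trdeg}\big(N_\xi(\mathbf y_\xi)/N_\xi\big)=k-1. \tag{7}$$

**Step 2: linearization.** Let $\xi$ be large and satisfy (1) for our index $s$. Put $\gamma=\gamma(k,\xi,0)$. By (6), we have $\gamma>\gamma_0$. Also, $\gamma$ exceeds every exponent of $\tilde F_\alpha$ for $\alpha\notin J$.

Write $\tilde F=U+Z$, where $U$ collects the terms of exponent less than $\gamma$. Then $Z_\alpha=0$ for $\alpha\notin J$. All exponents of $\tilde F$ are nonnegative, so Taylor's formula at $\tilde F$ gives
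$$Q(U)=-\sum_{\alpha\in J}\partial_\alpha Q(\tilde F)\,Z_\alpha+(\text{terms of exponent}\ge2\gamma). \tag{8}$$

By Proposition 7 and (1), every formal summand of (5) with exponent at most $\gamma$ lies in $E_\xi$, except for the summands
$$c_s(\xi)\,t^{-(j+1)/k}\,y_\xi^{(j)}\quad\text{of }\tilde F_{(s,j)}.$$
These have exponent exactly $\gamma$.

Each term of $Q(U)$ is a polynomial in finitely many terms of $U$, so it lies in $E_\xi$. The same holds for each $v_\alpha$, since $\gamma_0<\gamma$. Comparing the terms of exponent $\gamma_0+\gamma<2\gamma$ in (8), we obtain
$$\sum_jv_j\,y_\xi^{(j)}\in E_\xi,\qquad v_j:=t^{-(j+1)/k}v_{(s,j)}\in E_\xi. \tag{9}$$
The $v_j$ do not depend on $\xi$ and are not all zero.

**Step 3: contradiction.** Equation (2) gives polynomials $R_{j,l}\in\mathbb C[w]$ such that
$$y^{(j)}=\sum_{l=0}^{k-2}R_{j,l}(w)\,y^{(l)}$$
for every solution $y$. By induction on $j$, we have $(k-1)\deg R_{j,l}+l\le j$, with equality when $l\equiv j\pmod{k-1}$.

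By (7) and (9), $\sum_jv_jR_{j,l}(w_\xi)=0$ for each $l$. This holds for infinitely many distinct elements $w_\xi$ of the field $\mathbb T$. So $\sum_jv_jR_{j,l}$ is the zero polynomial over $\mathbb T$.

Take the largest $j$ with $v_j\ne0$, and take $l\equiv j\pmod{k-1}$. Then $\deg R_{j,l}>\deg R_{j',l}$ for all $j'<j$, so this polynomial is nonzero. This contradiction proves Theorem 3. ∎

## 6. Proof of Theorem 2

Let $j\ge1$ and $\omega=e^{i\beta}$. The function $\mathbf 1_{x>0}\,x^je^{-tdx^k+i\beta x}$ is continuous and rapidly decreasing, and its Fourier transform is $O(\xi^{-2})$. Poisson summation gives
$$\Theta_{k,d,\omega,j}(e^{-t})=d^{-(j+1)/k}F_{k,c,j}(t),$$
where $c$ is the indicator function of $d^{-1/k}(\beta+2\pi\mathbb Z)$.

Fix $k$. Two of these progressions with the same $d$ and different $\omega$ are disjoint. Two with $d\ne d'$ share at most one point, because $(d/d')^{1/k}$ is irrational. So every finite subfamily satisfies the hypothesis of Theorem 3. Hence the $\Theta_{k,d,\omega,j}$ with $j\ge1$ are algebraically independent over $\mathbb C$.

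Put $\delta=z\,d/dz$, so that $\delta\Theta_{k,d,\omega,j}=d\,\Theta_{k,d,\omega,j+k}$. Let $f_1,\dots,f_r$ be distinct members of the family with $0\le j<k$. We have just shown that $\delta f_1,\dots,\delta f_r$ are differentially independent over $\mathbb C$.

The field $\mathcal D$ has differential transcendence degree $0$ over $\mathbb C$, and this degree is additive in towers. So $f_1,\dots,f_r$ are differentially independent over $\mathcal D$. Up to nonzero constants, every $\Theta_{k,d,\omega,j}$ is uniquely an iterated $\delta$-derivative of a member with $0\le j<k$. This proves the first assertion.

For the second, write $m=dr^k$ with $d$ free of $k$-th powers. Then
$$\theta_k(z^m)=\frac1r\sum_{\omega^r=1}\Theta_{k,d,\omega,0}(z).$$
These linear forms are linearly independent, because a primitive $r$-th root of unity does not occur for any smaller $r$. ∎

## 7. Proof of Theorem 1

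In degree $1$ the series is rational.

### Degree $k\ge3$

We remove the lower-order terms of $P$ by rescaling near roots of unity of large prime order.

Let $b$ be the leading coefficient of $P$. For a large prime $p$, put $e_p(x)=e^{2\pi ix/p}$ and
$$c_{p,a}(m)=p^{-1/2}\sum_{x\bmod p}e_p(aP(x)-mx)\qquad(m\in\mathbb Z).$$
Weil's bound [W] gives $|c_{p,a}(m)|\le k-1$ whenever $p\nmid a$.

**Lemma 9.** *Along some sequence of pairs $(p,a)$ with $p\nmid a$ and $p\to\infty$, the functions $c_{p,a}$ converge pointwise to a function $c$ that is nonzero at infinitely many positive integers.*

*Proof.* The Fejér kernel $\Phi_N(x)=\sum_{|m|<N}(1-|m|/N)e^{2\pi imx}$ is nonnegative, and $\Phi_N(0)=N$. For $p>N$, orthogonality gives
$$\sum_{a\bmod p}\ \sum_{|m|<N}\Big(1-\frac{|m|}N\Big)|c_{p,a}(m)|^2=\sum_{\substack{x,y\bmod p\\P(x)\equiv P(y)}}\Phi_N\Big(\frac{x-y}p\Big)\ge pN.$$
The class $a=0$ contributes $p$. So the mean of $\sum_{|m|<N}|c_{p,a}(m)|^2$ over $a\not\equiv0$ is at least $N-1$.

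Let $\mathbb P_p$ be the distribution of $c_{p,a}$, for uniform $a\not\equiv0$, on the compact metrizable space $\{|z|\le k-1\}^{\mathbb Z}$. Let $\mathbb P$ be a weak limit of a subsequence of these measures. Then
$$\int\frac1N\sum_{|m|<N}|c(m)|^2\,d\mathbb P(c)\ge1-\frac1N\qquad\text{for all }N.$$
If every $c$ in the support of $\mathbb P$ had finite support, the left side would tend to $0$ by dominated convergence. So the support of $\mathbb P$ contains some $c$ with infinitely many nonzero values. This $c$ is a limit of functions $c_{p,a}$ with $p\to\infty$.

Finally, $c_{p,-a}(m)=\overline{c_{p,a}(-m)}$. Replacing $a$ by $-a$ if necessary gives infinitely many nonzero values at positive integers. ∎

Multiplying the series by a power of $z$, we may assume that $P(0)=0$. Put $S_j(z)=\sum_{n\ge1}n^jz^{P(n)}$. The derivatives $\delta^lS_0=\sum P(n)^lz^{P(n)}$, for $l\ge1$, are linearly independent linear forms in $S_1,S_2,\dots$. It therefore suffices to prove that $S_1,S_2,\dots$ are algebraically independent over $\mathbb C$.

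Fix $t$ with $\operatorname{Re}t>0$. Put $z_p=e_p(a)\exp(-t/(bp^k))$ and $P_p(x)=P(px)/(bp^k)$. Fourier inversion gives
$$e_p(aP(n))=p^{-1/2}\sum_{m\bmod p}c_{p,a}(m)e_p(mn).$$
Poisson summation then gives, for $j\ge1$,
$$p^{-j-1/2}S_j(z_p)=\sum_{m\in\mathbb Z}c_{p,a}(m)\int_0^\infty x^je^{-tP_p(x)+2\pi imx}dx.$$

The monic polynomials $P_p$ tend to $x^k$ coefficientwise. Two integrations by parts bound the integrals by $O((1+|m|)^{-2})$, uniformly in $p$. Along the sequence of Lemma 9, the right side therefore tends to $F_{k,c,j}(t)$, where we regard $c$ as a weight on $2\pi\mathbb Z$.

Suppose that $Q(S_1,\dots,S_N)=0$ with $Q\ne0$. Give the $j$-th variable degree $j+\frac12$, and let $Q_0$ be the part of $Q$ of highest degree. Evaluate the relation at $z_p$, divide by $p^{\deg Q_0}$, and pass to the limit. We obtain
$$Q_0\big(F_{k,c,1}(t),\dots,F_{k,c,N}(t)\big)=0\qquad(\operatorname{Re}t>0).$$
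This contradicts Theorem 3.

### Degree $2$

Put $x_0=a_1/(2a_2)$ and $z=e^{-t/a_2}$. Up to an exponential factor and finitely many exponential summands, the series equals
$$f(t)=\sum_{x\in x_0+\mathbb Z,\ x>0}e^{-tx^2}.$$
These changes do not affect differential algebraicity. If $2x_0\in\mathbb Z$, then $2f$ or $2f+1$ is one of Jacobi's theta constants, which are differentially algebraic [J].

Assume that $2x_0\notin\mathbb Z$. We compare the Borel sums on the two sides of the positive real axis. Their difference is the known Stokes jump of a partial theta series (see [HLSS]). The way we use it follows the idea of Écalle's bridge equation.

Take $\mathcal K=\{2\}$, $\Xi=2\pi\mathbb Z$ and $c(2\pi m)=e^{-2\pi imx_0}$. Poisson summation gives $(-d/dt)^lf=F_{2,c,2l}$ for $l\ge1$. We must show that, for every $N$, the components of $F=(F_{2,c,2l})_{1\le l\le N}$ are algebraically independent over $\mathbb C$.

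For $k=2$ we have $\nu_+=1$, $\nu_-=0$ and $A_0(w)=\sqrt\pi\,e^{w^2/4}$. Write $A_0^{(2l)}(w)=T_l(w)e^{w^2/4}$, where $T_l$ is an even polynomial of degree $2l$. Put
$$q=e^{-\pi^2/t},\qquad\mathbf v_m=\big(t^{-l-1/2}\,T_l(2\pi im\,t^{-1/2})\big)_{1\le l\le N}\in K^N.$$
Formula (5) and its mirror image in the direction $-\phi$ read
$$F=H+\sum_{m\ge1}e^{-2\pi imx_0}\mathbf v_mq^{m^2}=H^*+\sum_{m\ge1}e^{2\pi imx_0}\mathbf v_mq^{m^2}.$$
Here $H$ has components in $\mathcal A$, and $H^*$ has components in the corresponding algebra for the direction $-\phi$. Both are holomorphic on $\operatorname{Re}t>0$. They have the same expansion $\hat H$, because Lemma 5 gives the same series for every $g_\nu$. Their difference is
$$H^*-H=\Sigma:=-2i\sum_{m\ge1}\sin(2\pi mx_0)\,\mathbf v_m\,q^{m^2}.$$

Let $\mathfrak p\subset K[Y_1,\dots,Y_N]$ be the ideal of relations of $\hat H$, and let $Q\in\mathfrak p$. By (QA) in the direction $-\phi$ and analytic continuation, $Q(H^*)=0$ on $\operatorname{Re}t>0$. Lemma 4 then gives the formal identity $Q(\hat H+\Sigma)=0$. Equivalently, $Q(Y+\Sigma)\in\mathfrak p[[q]]$.

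So the translation $\exp(\Sigma\cdot\nabla)$ of $K[Y][[q]]$ preserves $\mathfrak p[[q]]$. It is the identity modulo $q$, so its logarithm $\Sigma\cdot\nabla$ also preserves $\mathfrak p[[q]]$. Taking coefficients of powers of $q$, we see that $\mathbf v_m\cdot\nabla$ preserves $\mathfrak p$ whenever $\sin(2\pi mx_0)\ne0$.

There are infinitely many such $m$. The components of $\mathbf v_m$ are polynomials in $m$ of distinct degrees, so these vectors span $K^N$. Thus the proper ideal $\mathfrak p$ is stable under all partial derivatives, which forces $\mathfrak p=0$.

Finally, suppose that $Q(F)=0$. Applying Lemma 4 and taking the term of exponent $0$ gives $Q(\hat H)=0$. Hence $Q=0$, and Theorem 1 is proved. ∎
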